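\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\TT{\mathbb T}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\K{\mathcal K}
\def\LL{\mathcal L}
\theoremstyle{definition}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rem}[Th]{Remark}

\title{Generalized diffusion with a quadratic gradient term:\\ blow-up for the Kuramoto--Sivashinsky equation\\ in dimensions $n\geqslant 16$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\partial_t v=-\Delta^2v+k\Delta v-|\nabla v|^2$, which for $k=-1$ is the Kuramoto--Sivashinsky equation. For every $n\geqslant16$ and every $k\in\RR$, we prove that some smooth real solutions blow up in finite time, both on $n$-dimensional tori of arbitrary periods and on $\RR^n$. We first construct infinitely many smooth self-similar profiles in dimensions $16$ to $45$. Semigroup techniques then transfer the singularity to the full equation, including on cylinders with five types of boundary conditions.
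\end{abstract}

\section{Introduction}

This article deals with the nonlinear generalized diffusion problem
\begin{equation}\label{KS}
\left\{\begin{array}{ll}
\partial_t v=-\Delta^2v+k\Delta v-|\nabla v|^2, & t>0,~x\in\Omega,\\[2pt]
v(0,x)=v_0(x), & x\in\Omega,
\end{array}\right.
\end{equation}
where $k\in\RR$, $v$ is real-valued and $\Omega$ is a torus $\TT^n$, the space $\RR^n$ or a cylinder in $\RR^n$. For $k=-1$, this is the Kuramoto--Sivashinsky equation. The field $\mathbf u=2\nabla v$ solves its other usual form,
\begin{equation}\label{KSvec}
\partial_t\mathbf u+(\mathbf u\cdot\nabla)\mathbf u=-\Delta^2\mathbf u+k\Delta\mathbf u,
\end{equation}
which for $k=0$ is the hyperviscous Burgers equation.

The linear part of \eqref{KS} models long and short range dispersal in population dynamics \cite{CM}. The full equation arises for reaction-diffusion waves \cite{KT} and for flame fronts \cite{Siv}. On a cylinder $\Omega=(x_-,x_+)\times\omega$, with $\omega\subset\RR^{n-1}$ bounded and smooth, we impose $v=\Delta v=0$ on the lateral boundary and one of the following conditions on the two bases:
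\begin{equation}\label{BC}
\begin{array}{lll}
\text{(BC1)}~~v=\partial_1^2v=0,\quad & \text{(BC2)}~~\partial_1v=\Delta v=0,\quad & \text{(BC3)}~~v=\partial_1v=0,\\[2pt]
\text{(BC4)}~~\partial_1v=\partial_1^2v=0, & \text{(BC5)}~~v=\Delta v=0. &
\end{array}
\end{equation}
Labbas, Maingot and Thorel \cite{LMT} proved that the corresponding realizations of $-\Delta^2+k\Delta$ generate analytic semigroups in $L^p(\Omega)$. Such a result gives local solutions of semilinear problems like \eqref{KS}. The next question is whether these solutions are global. With $\Delta$ in place of $-\Delta^2+k\Delta$, the answer is positive on $\TT^n$ and $\RR^n$ by the maximum principle, but that principle is lost at the fourth order.

For \eqref{KS}, this is a long-standing problem. Solutions are global when $n=1$, see \cite{NST} and \cite{Tad}. When $n=2$, global existence is known under restrictions, for instance on thin domains \cite{ST} or for small data in the absence of growing modes \cite{AM}. Blow-up has been obtained for modified problems: in \cite{BBT} when the square of the gradient is replaced by a higher power, and in \cite{Pok}, \cite{GMP} and \cite{LT} under special boundary conditions which drive the singularity. To our knowledge, no singularity arising from smooth real data was known on a torus or on the whole space, in any dimension.

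In this work, we show that \emph{global regularity fails for \eqref{KS} in every dimension $n\geqslant16$}. For every $k$, on $\TT^n$ with arbitrary periods and on $\RR^n$, there is $v_0\in C_c^\infty$ whose solution is smooth up to a finite time $T$ and satisfies
$$
\|v(t)\|_\infty\sim C_1(T-t)^{-1/2},\qquad \|\nabla v(t)\|_\infty\sim C_2(T-t)^{-3/4},\qquad C_1,C_2>0 .
$$
For $16\leqslant n\leqslant45$, the same holds on every cylinder with each of the conditions \eqref{BC}, and the singularity forms at a prescribed interior point. For $n\geqslant46$, it holds on cylinders with a rotational symmetry. We do not settle the dimensions $2\leqslant n\leqslant15$, which include the physical ones.

The singularity is self-similar, and the main task is to construct its profile. We obtain it by matching, near a singular steady state around which a regular steady state oscillates. This mechanism is known for the supercritical heat equation, see \cite{Troy}, \cite{BQ} and \cite{CRS}. Here the profile equation has order four and its nonlinearity is not variational. Two ingredients make the matching possible. The first is a Lyapunov function, obtained by adding a cubic term to the classical one of Barbashin \cite{Bar}; it works down to dimension $16$, where the singular steady state becomes attracting. The second is an invariant cone, which gives the required nondegeneracy. To pass from the profile to \eqref{KS}, we use three known ideas: stability up to finitely many directions as in \cite{CRS} and \cite{MRRS}, inner--outer gluing as in \cite{CdPM}, and concentration on a sphere as in \cite{Rap}.

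The plan is the following. Section~\ref{S2} collects the classical results that we use. In section~\ref{S3}, we construct the profiles. In section~\ref{S4}, we prove blow-up for a general realization of $-\Delta^2+k\Delta$ generating an analytic semigroup. Section~\ref{S5} applies this to tori, to $\RR^n$ and to cylinders.

\section{Definitions and prerequisites}\label{S2}

\subsection{Function spaces and the biharmonic heat kernel}

We write $C_0^j(\RR^d)$ for the space of $C^j$ functions whose derivatives of order at most $j$ tend to $0$ at infinity, and $C_0=C_0^0$. The space $C_b^1(\overline\Omega)$ consists of the $C^1$ functions which are bounded together with their gradient. These spaces carry the supremum norms. The kernel $K_t$ of $e^{-t\Delta^2}$ on $\RR^d$ is a rescaled Schwartz function, so that
\begin{equation}\label{kernel}
\|\partial^\beta K_t\|_{L^1}=C_\beta\,t^{-|\beta|/4},\qquad t>0 .
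\end{equation}

\subsection{Prerequisites}

\begin{Lem}[Levinson; \cite{CL}, Chapter 3, Theorem 8.1]\label{Lev}
Let $A$ be a matrix with simple eigenvalues $\gamma_j$ and eigenvectors $e_j$. Let $R$ be a continuous integrable matrix function on a half-line. Then $Y'=(A+R(s))Y$ has a basis of solutions of the form $e^{\gamma_js}(e_j+o(1))$ at the infinite end of this half-line.
\end{Lem}

\begin{Lem}\label{PL}
An entire function of order less than $1/2$ which is bounded on $[0,+\infty)$ is constant.
\end{Lem}
This follows from the Phragm\'en--Lindel\"of theorem in the slit plane and Liouville's theorem.

\begin{Lem}[\cite{EN}, Theorem V.3.7]\label{QC}
Let $S$ be a $C_0$-semigroup and $\delta\in\RR$. Assume that the distance from $e^{\delta\tau}S(\tau)$ to the compact operators tends to $0$ as $\tau\to+\infty$. Then there is a projection $\Pi$ of finite rank, commuting with $S$, such that $\|S(\tau)(I-\Pi)\|\leqslant Ce^{-\delta\tau}$. On the range of $\Pi$, the eigenvalues of the generator have real part at least $-\delta$.
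\end{Lem}
Here $\Pi$ is the spectral projection for the half-plane $\{\mathrm{Re}\geqslant-\delta\}$, so it is real when $S$ is real.

\begin{Lem}[\cite{Lun}, section 7.1]\label{LWP}
Let $\A$ generate an analytic $C_0$-semigroup on $\E$. Let $\E_1$ be a Banach space with $D(\A)\subset\E_1\subset\E$ continuously and $\|u\|_{\E_1}\leqslant C\|u\|_{D(\A)}^\vartheta\|u\|_\E^{1-\vartheta}$ for some $\vartheta\in(0,1)$. Let $f:\E_1\to\E$ be Lipschitz on bounded sets and let $v_0\in D(\A)$. Then the equation
$$v(t)=e^{t\A}v_0+\int_0^te^{(t-t')\A}f(v(t'))\,dt'$$
has a unique maximal solution $v\in C([0,T_{\max});\E_1)$. It belongs to $C^1([0,T_{\max});\E)\cap C([0,T_{\max});D(\A))$ and solves $v'=\A v+f(v)$.
\end{Lem}

\section{The self-similar problem}\label{S3}

The function $(T-t)^{-1/2}U\big(x/(T-t)^{1/4}\big)$ solves the equation in \eqref{KS} with $k=0$ on $\RR^d$ if and only if
\begin{equation}\label{prof}
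\Delta^2U+\frac14\,y\cdot\nabla U+\frac12\,U+|\nabla U|^2=0,\qquad y\in\RR^d .
\end{equation}
In this section, we look for smooth radial solutions of \eqref{prof} which decay at infinity.

\subsection{Assumptions, main results and some remarks}

\subsubsection{Assumptions}

We assume
$$(H)\qquad 16\leqslant d\leqslant45 .$$
We set $m=d-7\geqslant9$ and
$$a=2m,\qquad b=m^2-4m-13,\qquad \mu=4(m+1)(m+3)=4(d-4)(d-6),$$
so that
$$P(\gamma):=(\gamma-4)(\gamma+d-4)(\gamma+d-6)=\gamma^3+a\gamma^2+b\gamma-\mu .$$
We will use the inequalities
\begin{equation}\label{ab}
ab-\mu=2m^3-12m^2-42m-12>0\qquad\text{and}\qquad b\geqslant a^2/12 .
\end{equation}
They hold for $m=9$, hence for $m\geqslant9$, because $(ab-\mu)/m^3$ and $b/m^2$ increase with $m$.

\subsubsection{Main results}

\begin{Th}\label{ThProf}
Assume $(H)$. Then \eqref{prof} has a sequence of radial solutions $U_j\in C^\infty(\RR^d)\cap C_0^3(\RR^d)$ such that $0<\Delta U_j(0)\to+\infty$ and
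\begin{equation}\label{decay}
|U_j(y)|+|y|\,|\nabla U_j(y)|\leqslant C_j|y|^{-2}.
\end{equation}
Moreover, $\lim_{|y|\to\infty}|y|^2U_j(y)$ exists and tends to $-\mu/2$ as $j\to+\infty$.
\end{Th}

Near the origin, these profiles are modelled on the following steady state.

\begin{Prop}\label{PropQ}
Let $d\geqslant16$ and $\alpha>0$. The smooth radial solution of
$$\Delta^2Q+|\nabla Q|^2=0,\qquad Q(0)=0,\quad\Delta Q(0)=\alpha,$$
exists on the whole of $\RR^d$. The function $z(s)=e^{3s}\partial_rQ(e^s)$ is positive and bounded, and $(z,z',z'')\to(\mu,0,0)$ as $s\to+\infty$.
\end{Prop}

\subsubsection{Some remarks}

\begin{Rem}
The function $-\frac\mu2|y|^{-2}$ is a singular solution of both \eqref{prof} and the steady equation. The radial dynamics near it are governed by the roots of $P+2\mu$. For $7\leqslant d\leqslant15$ we have $ab<\mu$, and these roots are not all in the left half-plane. For $d\geqslant46$ they are all real. This explains the two bounds in $(H)$.
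\end{Rem}

\subsection{Preliminary results}

\subsubsection{Reduction to a first order system}

Let $r=|y|=e^s$ and $\rho=r^4/4$. In this section, a prime or $D$ denotes $d/ds$. For a radial function $U$, we set
$$\phi=r^2U+\frac\mu2,\qquad z=r^3\partial_rU=\mu+\phi'-2\phi,\qquad h=r^6\Big(\frac14r\partial_rU+\frac12U\Big)=\rho\,\phi' .$$
Since $r^6\Delta^2U=P(D)z$, equation \eqref{prof} reads $P(D)z+z^2+h=0$, that is,
\begin{equation}\label{phi}
(P(D)+2\mu)(D-2)\phi+\rho\,\phi'+(\phi'-2\phi)^2=0 .
\end{equation}
We also have $h'=6h+\rho z'$. The vector $Y=(z-\mu,z',z'',h)$ is an invertible linear function of $(\phi,\phi',\phi'',\phi''')$. Hence \eqref{phi} is equivalent to
\begin{equation}\label{sys}
Y'=(A+\rho B)Y+N(Y),\qquad
A=\begin{pmatrix}0&1&0&0\\0&0&1&0\\-\mu&-b&-a&-1\\0&0&0&6\end{pmatrix},
\end{equation}
where $BY=(0,0,0,Y_2)$ and $N(Y)=(0,0,-Y_1^2,0)$. The eigenvalues of $A$ are $6$ and the roots of $P+2\mu$.

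\begin{Lem}\label{roots}
Assume $(H)$. The roots of $P+2\mu$ are $-\nu$ and $-\sigma\pm i\varpi$, with $\varpi>0$ and $0<\sigma<d-4<\nu$.
\end{Lem}

\begin{proof}
We have $P\geqslant0$ on $[4-d,6-d]\cup[4,+\infty)$. On $[6-d,4]$,
$$-P(\gamma)\leqslant(4-\gamma)(\gamma+d-5)^2\leqslant\tfrac4{27}(d-1)^3<2\mu .$$
Indeed, $(d-1)^3/\big((d-4)(d-6)\big)$ increases for $d\geqslant16$ and equals $85184/1599<54$ at $d=45$. On $(-\infty,4-d]$, the derivative of $P$ is positive. So $P+2\mu$ has exactly one real root $-\nu$; it is simple and $\nu>d-4$. As $P(-a)+2\mu=\mu-ab<0$, we have $\nu<a$. Therefore $2\sigma=a-\nu\in(0,d-10)$.
\end{proof}

We fix linear coordinates $(\zeta,\ell_-,\ell_+):\RR^4\to\CC\times\RR\times\RR$ such that
$$\zeta\circ A=(-\sigma+i\varpi)\zeta,\qquad \ell_-\circ A=-\nu\ell_-,\qquad \ell_+(W)=W_4 .$$
We apply Lemma~\ref{Lev} at $-\infty$, choosing real solutions for the real eigenvalues and conjugate ones for the complex pair. This shows that the solutions of
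\begin{equation}\label{lin}
Y'=(A+\rho B)Y
\end{equation}
are the functions $M(s)e^{sA}W$, $W\in\RR^4$, where $M(s)$ is a real invertible matrix and $M(s)\to I$ as $s\to-\infty$.

The next lemma provides the invariant cone.

\begin{Lem}\label{cone}
Let $V,\varrho\geqslant0$ be continuous on $(-\infty,s_0]$, and let
$$P(D)u+Vu+h=0,\qquad h'=6h+\varrho u' .$$
Set $u_1=-(D+d-4)u$ and $u_2=-(D+d-6)u_1$. If $u>0$ and $u_1,u_2,h\geqslant0$ at $s_0$, then $u(s)\geqslant u(s_0)e^{(d-4)(s_0-s)}$ for all $s\leqslant s_0$.
\end{Lem}

\begin{proof}
We have
$$\begin{array}{ll}
-u'=(d-4)u+u_1,\qquad & -u_1'=(d-6)u_1+u_2,\\[2pt]
-u_2'=-4u_2+Vu+h,\qquad & -h'=-6h+\varrho\big((d-4)u+u_1\big).
\end{array}$$
The off-diagonal coefficients are nonnegative, so the four functions remain nonnegative as $s$ decreases. The first equation then gives the result.
\end{proof}

Finally, we describe the solutions which are smooth at the origin. For $\alpha>0$ and $\beta,\varepsilon\in\RR$, consider the radial problem
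\begin{equation}\label{reg}
\Delta^2Q+(\partial_rQ)^2+\beta+\varepsilon\Big(\frac14r\partial_rQ+\frac12Q\Big)=0,\qquad Q(0)=0,\quad\Delta Q(0)=\alpha .
\end{equation}
With $\mathcal If(r)=\int_0^rt^{1-d}\int_0^tq^{d-1}f(q)\,dq\,dt$, it takes the form
$$Q=\frac{\alpha r^2}{2d}-\mathcal I^2\Big[(\partial_rQ)^2+\beta+\varepsilon\Big(\frac14r\partial_rQ+\frac12Q\Big)\Big].$$
The contraction principle in $C^1([0,r_1])$, with $r_1$ small, gives a unique local solution. It is of class $C^1$ in the parameters, and smooth in $y$ by elliptic regularity. For $r\geqslant r_1$, it is continued as the solution of a regular differential equation.

\subsubsection{The steady state: proof of Proposition~\ref{PropQ}}

Take $\beta=\varepsilon=0$ in \eqref{reg} and set $q=z/\mu$. Then
\begin{equation}\label{q}
q'''+aq''+bq'+\mu(q^2-q)=0,
\end{equation}
and $q^{(j)}\sim4^j\frac{\alpha}{d\mu}e^{4s}$ as $s\to-\infty$. Let $(-\infty,s_*)$ be the largest interval on which $q$ exists and satisfies
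$$q>0\qquad\text{and}\qquad q'>-a/3 .$$

\emph{Step 1: bounds.} Equation \eqref{q} can be written $(D+d-4)(D+d-6)(4q-q')=\mu q^2$. Integrating from $-\infty$, we get
\begin{align}
(D+d-6)(4q-q')(s)&=\mu\int_0^\infty e^{-(d-4)t}q(s-t)^2\,dt,\label{conv1}\\
(4q-q')(s)&=\frac\mu2\int_0^\infty\big(e^{-(d-6)t}-e^{-(d-4)t}\big)q(s-t)^2\,dt .\label{conv2}
\end{align}
By \eqref{conv2}, $q'\leqslant4q$, so $q(s-t)\geqslant e^{-4t}q(s)>0$ for $s<s_*$. Using \eqref{conv2} again, we find $q'\leqslant4q-c_0q^2$ with $c_0>0$. Hence $q\leqslant4/c_0$. By \eqref{conv1} and \eqref{conv2}, $q'$ and $q''$ are also bounded on $(-\infty,s_*)$. Moreover, the positivity of \eqref{conv1} means that
\begin{equation}\label{ineq}
q''+aq'\leqslant4(d-6)q+(d-4)q' .
\end{equation}

\emph{Step 2: the Lyapunov function.} We set
\begin{align*}
E&=a\mu\Big(\frac{q^3}3-\frac{q^2}2\Big)+\mu(q^2-q)q'+\frac b2(q')^2+\frac12(q''+aq')^2+\frac{2a}3(q')^3,\\
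G&=ab+\mu-2\mu q-2aq'' .
\end{align*}
Differentiating and using \eqref{q}, we obtain the two identities
$$E'=-G\,(q')^2,\qquad G'+aG=(ab-\mu)(a+2q')+2a\mu(q-1)^2 .$$
On $(-\infty,s_*)$, $G$ is bounded and $G'+aG\geqslant a(ab-\mu)/3$, by \eqref{ab}. Hence
\begin{equation}\label{Gpos}
G\geqslant(ab-\mu)/3>0 .
\end{equation}
Since $E(-\infty)=0$ and $q'>0$ near $-\infty$, the function $E$ is negative and nonincreasing on $(-\infty,s_*)$.

\emph{Step 3: $s_*=+\infty$.} Suppose that $s_*$ is finite. By Step 1, $q$ extends beyond $s_*$, and $E(s_*)<0$. At $s_*$, one of the two following cases occurs.

\begin{itemize}
\item First case: $q=0$. Then $-a/3\leqslant q'\leqslant0$, and \eqref{ineq} gives $|q''+aq'|\geqslant(d-4)|q'|$. Thus
$$E\geqslant\Big(\frac{b+(d-4)^2}2-\frac{2a^2}9\Big)(q')^2=\Big(\frac{m^2}9+m-2\Big)(q')^2\geqslant0 .$$

\item Second case: $q'=-a/3$ and $q\geqslant0$. We have
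$$\frac b2+\frac\mu{2a}=\frac{m^2}2-m-\frac52+\frac3m\leqslant\frac{a^2}8 .$$
So $G>0$ gives $q''\leqslant\frac{a^2}8-\frac\mu aq$, that is, $-(q''+aq')\geqslant\frac5{24}a^2+\frac\mu aq$. With \eqref{ab}, it follows that
$$E\geqslant\frac{a\mu}{24}\,q\,(8q^2-20q+13)+\Big(\frac1{216}+\frac{25}{1152}-\frac2{81}\Big)a^4>0,$$
since the quadratic factor has no real root.
\end{itemize}
Both cases contradict $E(s_*)<0$.

\emph{Step 4: convergence.} By Step 1 and \eqref{q}, all the derivatives of $q$ are bounded on $\RR$, and so is $E$. By \eqref{Gpos}, $q'\in L^2(\RR)$. Hence $q'$, $q''$ and $q'''$ tend to $0$ at $+\infty$, and \eqref{q} shows that $q$ tends to $0$ or to $1$. The limit of $E$ is negative, so $q\to1$. \qed

\medskip
We denote by $Y_*=(z-\mu,z',z'',0)$ the corresponding solution of $Y'=AY+N(Y)$.

\begin{Lem}\label{spiral}
Assume $(H)$. Then $Y_*(s)=O(e^{-\sigma s})$ as $s\to+\infty$, and the limit
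$$\zeta_*=\lim_{s\to+\infty}e^{(\sigma-i\varpi)s}\zeta(Y_*(s))$$
exists and is not zero. Moreover, $Y_*(0)$ and $\zeta_*$ tend to $0$ as $\alpha\to+\infty$.
\end{Lem}

\begin{proof}
By Proposition~\ref{PropQ} and Lemma~\ref{roots}, $u=z-\mu$ tends to $0$ exponentially. It solves $P(D)u+Vu=0$, where $V=z+\mu>0$ and $V-2\mu$ is integrable at $+\infty$. Lemma~\ref{Lev} gives the bound on $Y_*$ and the existence of $\zeta_*$.

If $\zeta_*=0$, the same lemma gives $(u,u',u'')=ce^{-\nu s}\big((1,-\nu,\nu^2)+o(1)\big)$ with $c\neq0$. As $\nu>d-4$, Lemma~\ref{cone} applies to $u/c$, with $h=\varrho=0$ and $s_0$ large. Then $u$ is unbounded at $-\infty$, which is false.

Finally, by scaling, replacing $\alpha$ with $e^{4l}\alpha$ replaces $Y_*$ with $Y_*(\cdot+l)$. This proves the last statement.
\end{proof}

\subsubsection{Solutions which decay at infinity}

\begin{Lem}\label{outer}
Assume $(H)$. For $c$ near $0$ in $\RR^2$, there are solutions $\phi^c$ of \eqref{phi} on $[0,+\infty)$, with $\phi^0=0$ and associated vectors $Y^c$, which have the following properties.
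\begin{enumerate}
\item The function $\phi^c$ and its first two derivatives are bounded, and its third derivative is $O(r^{4/3})$. The limit $\phi^c(+\infty)$ exists and is $O(|c|)$.
\item The map $W^{\rm out}(c)=M(0)^{-1}Y^c(0)$ is of class $C^1$ and satisfies
$$W^{\rm out}(c)=c_1f_1+c_2f_2+o(|c|),\qquad \ell_-(W^{\rm out}(c))=c_2,$$
where $f_1,f_2\in\RR^4$ and $\zeta(f_1)\neq0$.
\end{enumerate}
\end{Lem}

\begin{proof}
\emph{Step 1: construction.} Let $\kappa=\rho^{1/3}$ and $t=\frac34\kappa$, so that $d/dt=\kappa^{-1}D$. We set
$$X=(X_1,X_2,X_3)=(\kappa\phi',\phi'',\kappa^{-1}\phi''').$$
Then \eqref{phi} becomes
$$\frac{d\phi}{dt}=\kappa^{-2}X_1,\qquad\frac{dX}{dt}=JX+R(t,\phi,X),\qquad JX=(X_2,X_3,-X_1).$$
Here $R$ is a polynomial of degree two in $(\phi,X)$, without constant term, whose coefficients are $O(1/t)$. The eigenvalues of $J$ are $-1$, with eigenvector $(1,-1,1)$, and $e^{\pm i\pi/3}$. Let $\pi_-$ and $\pi_+$ be its stable and unstable projections. For $t\geqslant t_0$, consider
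\begin{align*}
\phi(t)&=c_1+\int_{t_0}^t\kappa^{-2}X_1\,dt',\\
X(t)&=c_2e^{t_0-t}(1,-1,1)+\int_{t_0}^te^{(t-t')J}\pi_-R\,dt'-\int_t^\infty e^{(t-t')J}\pi_+R\,dt' .
\end{align*}
On the unit ball of bounded continuous functions, the integral terms define a smooth map with Lipschitz constant $O(1/t_0)$. We fix $t_0$ large. For small $c$, we get a solution which depends smoothly on $c$ and vanishes for $c=0$. It extends back to $s=0$ and satisfies statement 1.

The derivatives of $Y^c$ with respect to $c_1$ and $c_2$ at $c=0$ are independent solutions of \eqref{lin}. So the range $\mathcal T$ of $dW^{\rm out}(0)$ is a plane. For $W\in\mathcal T$, the function $\phi$ associated with $M(s)e^{sA}W$ is bounded at $+\infty$.

\emph{Step 2: $\ell_-$ does not vanish identically on $\mathcal T$.} Let $(u,u',u'',h)$ be the derivative of $Y^c$ with respect to $c_2$ at $c=0$. For this solution, $\phi=0$ and $X=(1,-1,1)+O(1/t_0)$ at $t_0$. At this point we thus have $u>0$, $h>0$ and
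$$u=O(\kappa^{-1}),\qquad u'=-1+O(\kappa^{-1}),\qquad u''=\kappa+O(1).$$
If $t_0$ has been chosen large enough, Lemma~\ref{cone} applies with $V=2\mu$ and $\varrho=\rho$. So $u$ grows at least like $e^{(d-4)|s|}$ at $-\infty$. On the other hand, $M(s)e^{sA}W=O(e^{\sigma|s|})$ at $-\infty$ when $\ell_-(W)=0$. Since $\sigma<d-4$, the claim follows.

We choose a basis $f_1,f_2$ of $\mathcal T$ with $\ell_-(f_1)=0$ and $\ell_-(f_2)=1$. By the inverse function theorem, a $C^1$ change of the parameter $c$ gives the two formulas of statement 2.

\emph{Step 3: $\zeta(f_1)\neq0$.} Otherwise $M(s)e^{sA}f_1=O(e^{6s})$ at $-\infty$. The solutions of \eqref{lin} with this property form a line. It is spanned by the solution associated with
$$\phi=r^2\sum_{j\geqslant0}p_jr^{4j},\qquad p_0=1,\qquad 4j\big(P(4j+2)+2\mu\big)p_j=-\Big(j-\frac12\Big)p_{j-1}.$$
We have $p_1\neq0$ and $|p_j|\leqslant C^j/(j!)^3$. So $\sum p_jZ^j$ is a nonconstant entire function of order at most $1/3$. By Lemma~\ref{PL}, $\phi$ is unbounded at $+\infty$. This contradicts $f_1\in\mathcal T$.
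\end{proof}

\subsubsection{Solutions which are smooth at the origin}

\begin{Lem}\label{inner}
Assume $(H)$. There is $\theta_0>0$ such that the following holds for each sufficiently large $\alpha$. For $L$ large and $|\theta|\leqslant\theta_0$, equation \eqref{prof} has a smooth radial solution in the closed unit ball with $\Delta U(0)=\alpha e^{4L}$. The associated vector $W^{\rm in}(L,\theta)=M(0)^{-1}Y(0)$ is continuous in $(L,\theta)$, and
$$e^{\sigma L}(\zeta,\ell_-,\ell_+)\big(W^{\rm in}(L,\theta)\big)=\big(e^{i\varpi L}\zeta_*+o(1),\,o(1),\,\theta\big)$$
as $L\to+\infty$, uniformly in $\theta$.
\end{Lem}

\begin{proof}
Let $e_+$ be the eigenvector of $A$ for the eigenvalue $6$ with $\ell_+(e_+)=1$. Let $\pi$ be the projection onto $\ker\ell_+$ along $e_+$. Then $|e^{tA}\pi|\leqslant Ce^{-\sigma t}$ for $t\geqslant0$. Below, $o(1)$ refers to $L\to+\infty$ with $\alpha$ fixed.

\emph{Step 1: the initial curve.} If $Q$ solves \eqref{reg} with $\varepsilon=e^{-4L}$, then
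$$U(r)=e^{2L}\big(Q(e^Lr)+2\beta/\varepsilon\big)$$
solves \eqref{prof}, and $\Delta U(0)=\alpha e^{4L}$. Its vector $Y(-L)$ is determined by $\beta$, $\varepsilon$ and the derivatives of $Q$ at $r=1$. In particular,
$$Y_4(-L)=\beta+\varepsilon\Big(\frac14\partial_rQ(1)+\frac12Q(1)\Big).$$
By Proposition~\ref{PropQ}, we therefore have $Y(-L)=\mathcal Y(\beta,\varepsilon)$, where $\mathcal Y$ is defined and $C^1$ near $(0,0)$, with $\mathcal Y(0,0)=Y_*(0)$ and $\mathcal Y_4(\beta,0)=\beta$.

As $L\to+\infty$, the curves $\beta\mapsto M(-L)^{-1}\mathcal Y(\beta,e^{-4L})$ converge in $C^1$ to $\mathcal Y(\cdot,0)$. For $L$ large, they thus contain graphs
\begin{equation}\label{graph}
\{\eta\,e_++g_L(\eta):|\eta|\leqslant\eta_0\},\qquad g_L(\eta)\in\ker\ell_+ .
\end{equation}
Here $\eta_0>0$ and the Lipschitz bound for $g_L$ do not depend on $L$. Moreover, $g_L(\eta)$ is continuous in $(L,\eta)$ and $g_L(0)\to Y_*(0)$.

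\emph{Step 2: a boundary value problem.} For $t\in[0,L]$, set $W(t)=M(t-L)^{-1}Y(t-L)$. System \eqref{sys} becomes
\begin{equation}\label{W}
W'=AW+\widetilde N(t-L,W),\qquad\widetilde N(s,W)=M(s)^{-1}N(M(s)W).
\end{equation}
The map $\widetilde N$ is quadratic in $W$, with bounded coefficients for $s\leqslant0$. Since $N_4=0$ and $M(s)\to I$, the coefficients of $\widetilde N_4$ tend to $0$ as $s\to-\infty$.

On $C([0,L];\RR^4)$, we use the norm $\|W\|=\sup e^{\sigma t}|W(t)|$. For $\|W\|\leqslant R$, we define
\begin{align*}
H[W](t)&=\theta e^{-\sigma L}e^{-6(L-t)}-\int_t^Le^{-6(t'-t)}\widetilde N_4(t'-L,W(t'))\,dt',\\
\Gamma[W](t)&=H[W](t)\,e_++e^{tA}g_L\big(H[W](0)\big)+\int_0^te^{(t-t')A}\pi\widetilde N(t'-L,W(t'))\,dt' .
\end{align*}
By dominated convergence, both the size and the Lipschitz constant of $W\mapsto H[W](0)$ are $o(1)$. Hence $\Gamma$ is well defined for $L$ large, and
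$$\|\Gamma[W]\|\leqslant C_0\big(|\theta|+|Y_*(0)|+R^2\big)+o(1),\qquad\mathrm{Lip}\,\Gamma\leqslant C_0R+o(1),$$
where $C_0$ does not depend on $\alpha$, $L$ or $R$. We take $R=1/(4C_0)$ and $\theta_0=R/(4C_0)$. We then take $\alpha$ so large that $|Y_*(0)|\leqslant\theta_0$.

For $L$ large, $\Gamma$ is a contraction of the ball. Its fixed point $W$ solves \eqref{W} and starts on the graph \eqref{graph}. It therefore continues a smooth radial solution of \eqref{prof} up to $r=1$. We have $W^{\rm in}(L,\theta)=W(L)$, and continuity in $(L,\theta)$ follows from the uniqueness of the fixed point and the Arzel\`a--Ascoli theorem.

\emph{Step 3: asymptotics.} By construction, $\ell_+(W(L))=\theta e^{-\sigma L}$. As $\widetilde N(t-L,W(t))=O(e^{-2\sigma t})$ and $\nu>\sigma$, variation of constants gives $\ell_-(W(L))=o(e^{-\sigma L})$. It also gives
$$e^{(\sigma-i\varpi)L}\zeta(W(L))=\zeta(W(0))+\int_0^Le^{(\sigma-i\varpi)t}\,\zeta\big(\widetilde N(t-L,W(t))\big)\,dt .$$
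Now $W(0)\to Y_*(0)$ and $\widetilde N(t-L,\cdot)\to N$. So $W\to Y_*$ on bounded intervals, uniformly in $\theta$. The integrand is $O(e^{-\sigma t})$, so the right-hand side tends to
$$\zeta(Y_*(0))+\int_0^\infty e^{(\sigma-i\varpi)t}\,\zeta\big(N(Y_*(t))\big)\,dt=\zeta_* .\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{ThProf}}

Set $\gamma_0=|\zeta_*|/|\zeta(f_1)|>0$. By Lemma~\ref{spiral}, we can fix $\alpha$ so large that Lemma~\ref{inner} applies and $\gamma_0|\ell_+(f_1)|<\theta_0$. We choose $L_j\to+\infty$ such that $e^{i\varpi L_j}\zeta_*=\gamma_0\zeta(f_1)$.

We look for a solution of
\begin{equation}\label{match}
W^{\rm out}(c)=W^{\rm in}(L,\theta)
\end{equation}
in the form
$$L=L_j+l,\qquad c_1=\gamma e^{-\sigma L},\qquad c_2=\ell_-\big(W^{\rm in}(L,\theta)\big)=o(e^{-\sigma L}).$$
The $\ell_-$-components of the two sides of \eqref{match} then agree. We apply $e^{\sigma L}(\zeta,\ell_+)$ to their difference and obtain an equation $\Psi_j(\gamma,l,\theta)=0$ in $\CC\times\RR$. By Lemmas~\ref{outer} and~\ref{inner}, the maps $\Psi_j$ are continuous on a fixed neighbourhood of $(\gamma_0,0,\gamma_0\ell_+(f_1))$. There they converge uniformly to
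$$\Psi(\gamma,l,\theta)=\big((\gamma-\gamma_0e^{i\varpi l})\,\zeta(f_1),\ \gamma\,\ell_+(f_1)-\theta\big).$$
The map $\Psi$ vanishes at that point, and its differential is invertible because $\gamma_0\varpi\zeta(f_1)\neq0$. By Brouwer's degree, $\Psi_j$ has a zero in this neighbourhood for all large $j$.

By \eqref{match}, the inner and outer solutions have the same Cauchy data at $r=1$. Together they form a smooth radial solution $U_j$ of \eqref{prof} on $\RR^d$, and $\Delta U_j(0)=\alpha e^{4L}\to+\infty$. For $r\geqslant1$, we have $U_j=r^{-2}(\phi^c-\mu/2)$, where $c\to0$ as $j\to+\infty$. Statement 1 of Lemma~\ref{outer} gives the remaining assertions. \qed

\section{Return to the evolution problem}\label{S4}

We now consider the abstract Cauchy problem
\begin{equation}\label{ACP}
v'(t)=\A v(t)-|\nabla v(t)|^2,\qquad v(0)=v_0,
\end{equation}
in the real space $\E=L^p(\Omega)$.

\subsection{Assumptions and main results}

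\subsubsection{Assumptions}

Let $n\geqslant16$, $k\in\RR$ and $8n\leqslant p<+\infty$. We assume:
\begin{itemize}
\item[$(\mathcal H_1)$] $\Omega$ is $\RR^n$, a torus $\TT^n$ or a bounded Lipschitz domain of $\RR^n$;
\item[$(\mathcal H_2)$] $C_c^\infty(\Omega)\subset D(\A)\subset W^{4,p}(\Omega)$ and $\A u=-\Delta^2u+k\Delta u$;
\item[$(\mathcal H_3)$] $\A$ generates an analytic $C_0$-semigroup on $\E$.
\end{itemize}
When $n\geqslant46$, we write $x=(x',x'')\in\RR^{44}\times\RR^{n-44}$ and we also assume:
\begin{itemize}
\item[$(\mathcal H_4)$] $\Omega\subset\RR^n$, and both $\Omega$ and $D(\A)$ are invariant under the orthogonal transformations of $x''$.
\end{itemize}

Let $\E_1=W^{1,p}(\Omega)\cap C_b^1(\overline\Omega)$. The embedding $D(\A)\subset W^{4,p}(\Omega)$ is continuous by the closed graph theorem, and $n/(4p)\leqslant1/32$. By the Gagliardo--Nirenberg inequalities, Lemma~\ref{LWP} applies to \eqref{ACP} with $\vartheta=9/32$. These inequalities also give, for $0<t\leqslant1$,
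\begin{equation}\label{smooth}
\|e^{t\A}f\|_\infty\leqslant Ct^{-1/32}\|f\|_\E,\qquad\|e^{t\A}f\|_{\E_1}\leqslant Ct^{-9/32}\|f\|_\E .
\end{equation}

We set $d=\min(n,45)$ and fix $x_0\in\Omega$, with $x_0''\neq0$ if $n\geqslant46$. We introduce the variable $\xi\in\RR^d$ by
$$\xi=x-x_0\quad\text{if }n\leqslant45,\qquad\xi=(x'-x_0',\,|x''|-|x_0''|)\quad\text{if }n\geqslant46 .$$
The set $\Sigma=\{\xi=0\}$ is a point or a sphere. We fix $r_0>0$ so small that $\{|\xi|\leqslant3r_0\}$ is a compact tubular neighbourhood of $\Sigma$ in $\Omega$. Finally, $\chi=\chi(\xi)$ is a smooth function with values in $[0,1]$, equal to $1$ for $|\xi|\leqslant r_0$ and supported in $|\xi|<2r_0$.

\subsubsection{Main result}

\begin{Th}\label{ThMain}
Assume $(\mathcal H_1)$, $(\mathcal H_2)$, $(\mathcal H_3)$, and also $(\mathcal H_4)$ if $n\geqslant46$. Let $U$ be one of the profiles of Theorem~\ref{ThProf}. For every small enough $T>0$, there is $v_0\in C_c^\infty(\Omega)$ such that the maximal solution of \eqref{ACP} has $T_{\max}=T$ and
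$$v(t)=\frac{\chi(\xi)}{(T-t)^{1/2}}\,U\Big(\frac{\xi}{(T-t)^{1/4}}\Big)+e(t),$$
with
$$\|e(t)\|_\infty\leqslant C(T-t)^{-3/8}\qquad\text{and}\qquad\|\nabla e(t)\|_\infty\leqslant C(T-t)^{-5/8}.$$
In particular, as $t\to T$,
\begin{equation}\label{rates}
(T-t)^{1/2}\|v(t)\|_\infty\to\|U\|_\infty>0,\qquad(T-t)^{3/4}\|\nabla v(t)\|_\infty\to\|\nabla U\|_\infty>0 .
\end{equation}
Moreover, $v$ and $\nabla v$ remain bounded on every compact subset of $\Omega\setminus\Sigma$.
\end{Th}

\subsection{Study of the linearized semigroup}

In similarity variables, the linearization at $U$ is $\LL=\LL_0+\K$, where
$$\LL_0=-\Delta^2-\frac14\,y\cdot\nabla-\frac12\qquad\text{and}\qquad\K=-2\nabla U\cdot\nabla .$$
We do not need to locate its unstable eigenvalues.

\begin{Lem}\label{dich}
There is a $C_0$-semigroup $S$ on $C_0(\RR^d)$ whose orbits solve $\partial_\tau w=\LL w$ in the sense of distributions. There is also a projection $\Pi$ of finite rank, commuting with $S$ and with range in $C^\infty\cap C_0^3$, such that for $\tau>0$
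$$\|S(\tau)(I-\Pi)f\|_{C_0^3}\leqslant C(1+\tau^{-3/4})e^{-\tau/8}\|f\|_\infty,\qquad\|S(-\tau)\Pi f\|_{C_0^3}\leqslant Ce^{5\tau/32}\|f\|_\infty .$$
Here $S(-\tau)$ is the inverse of $S(\tau)$ on the range of $\Pi$.
\end{Lem}

\begin{proof}
The operator $\LL_0$ corresponds to the $C_0$-semigroup
$$S_0(\tau)f(y)=e^{-\tau/2}\,(K_{1-e^{-\tau}}*f)(e^{-\tau/4}y).$$
By \eqref{kernel}, $\|S_0(\tau)\|\leqslant Ce^{-\tau/2}$, and $S_0(\tau)$ maps $C_0$ into $C_0^j$ with norm $O(\tau^{-j/4})$ on bounded intervals. We define $S$ by
$$S(\tau)f=S_0(\tau)f+\int_0^\tau S_0(\tau-\tau')\,\K S(\tau')f\,d\tau' .$$
Since $\K:C_0^1\to C_0$ is bounded, iteration gives a unique solution with $\|S(\tau)f\|_{C_0^1}\leqslant C\tau^{-1/4}\|f\|_\infty$ on bounded intervals. This defines a $C_0$-semigroup whose orbits solve $\partial_\tau w=\LL w$. Inserting this bound into the integral, we get, on bounded intervals,
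\begin{equation}\label{S3est}
\|S(\tau)f\|_{C_0^3}\leqslant C\tau^{-3/4}\|f\|_\infty .
\end{equation}

As $\nabla U$ vanishes at infinity, $\K:C_0^3\to C_0$ is compact. So, for $\|f\|_\infty\leqslant1$ and $\delta\leqslant\tau'\leqslant\tau$, the above integrand stays in a compact subset of $C_0$. The integral over $(0,\delta)$ is $O(\delta^{3/4})$. Hence $S(\tau)-S_0(\tau)$ is compact, and Lemma~\ref{QC} applies with the rate $1/8$.

The range of $\Pi$ is its own image under $S(1)$, so it lies in $C_0^3$. It is invariant under the elliptic operator $\LL$, so its elements are smooth. The two estimates follow from Lemma~\ref{QC} and \eqref{S3est}, since $5/32>1/8$.
\end{proof}

\subsection{Norm estimates}

On functions of $\xi$ and for $|\xi|<2r_0$, we have
$$-\Delta^2+k\Delta=-\Delta_\xi^2+\B,\qquad\B=\sum_{|\beta|\leqslant3}b_\beta(\xi)\partial_\xi^\beta,\qquad b_\beta\in C_c^\infty(\RR^d).$$
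For $n\geqslant46$, this follows from $\Delta=\Delta_\xi+\frac{n-45}{|x_0''|+\xi_d}\partial_{\xi_d}$. In that case, we work only with functions which are radial in $x''$; this class is preserved by $e^{t\A}$, by $(\mathcal H_4)$. Scalar products of gradients are the same in $x$ and in $\xi$.

Let $\tilde\chi(\xi)$ be smooth, equal to $1$ for $|\xi|\leqslant2r_0$ and supported in $|\xi|<3r_0$. We seek $v$ in the form $v=\chi V+\psi$, where $V=V(t,\xi)$ is defined on $\RR^d$ and $\psi$ is defined on $\Omega$. A direct computation shows that $v$ solves the equation provided that
\begin{align}
\partial_tV&=-\Delta_\xi^2V-|\nabla V|^2+\B V-2\tilde\chi\nabla\psi\cdot\nabla V,\label{in}\\
\partial_t\psi&=\A\psi+\G,\label{out}
\end{align}
where
$$\G=[-\Delta^2+k\Delta,\chi]V+\chi|\nabla V|^2-|\nabla(\chi V)|^2-2V\nabla\chi\cdot\nabla\psi-|\nabla\psi|^2 .$$

Let $0<T\leqslant1$. We set
$$\lambda=(T-t)^{1/4}=e^{-\tau/4},\qquad\tau_0=-\log T,\qquad V(t,\xi)=\lambda^{-2}\big(U+w(\tau)\big)(\xi/\lambda).$$
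By \eqref{prof}, equation \eqref{in} becomes $\partial_\tau w=\LL w+\F$, with
$$\F=-|\nabla w|^2+\sum_{|\beta|\leqslant3}\lambda^{4-|\beta|}b_\beta(\lambda y)\,\partial^\beta(U+w)-2\lambda^3(\tilde\chi\nabla\psi)(t,\lambda y)\cdot\nabla(U+w).$$
Let $\mathcal X_T$ be the complete metric space of the pairs $(w,\psi)$ in $C([\tau_0,+\infty);C_0^3)\times C([0,T);\E_1)$ such that
$$\|(w,\psi)\|:=\max\Big(\sup\lambda^{-1/2}\|w\|_{C_0^3},\ \sup\lambda^{9/4}\|\psi\|_{\E_1}\Big)\leqslant1 .$$

\begin{Lem}\label{est}
For $(w,\psi)\in\mathcal X_T$, the functions $\F$ and $\G$ are continuous with values in $C_0$ and $\E$ respectively, and
$$\|\F\|_\infty\leqslant C\lambda^{3/4},\qquad\|\G\|_\E\leqslant C\lambda^{-5},$$
with $C$ independent of $T$. For two elements of $\mathcal X_T$, the differences of the corresponding $\F$ and $\G$ obey the same bounds, multiplied by the distance between these elements.
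\end{Lem}

\begin{proof}
Continuity is clear. The three terms of $\F$ are $O(\lambda)$, $O(\lambda)$ and $O(\lambda^{3-9/4})$.

The last term of $\G$ has norm at most $\|\nabla\psi\|_\infty\|\nabla\psi\|_{L^p}\leqslant C\lambda^{-9/2}$. The sum of the other terms is supported in the compact set $\{r_0\leqslant|\xi|\leqslant2r_0\}$. There, by \eqref{decay},
$$|V|+|\nabla V|\leqslant C\lambda^{-5/2}\qquad\text{and}\qquad|\nabla^2V|+|\nabla^3V|\leqslant C\lambda^{-5}.$$
The commutator has order three, so this sum is $O(\lambda^{-5})$.

Each term is affine in $(w,\psi)$ or is a product of two affine factors. The difference of two values of a factor obeys the bound just used for this factor, multiplied by the distance. This gives the last statement.
\end{proof}

\subsection{Proof of Theorem~\ref{ThMain}}

\emph{Step 1: the fixed point.} To $(w,\psi)\in\mathcal X_T$, we associate
\begin{align*}
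\widehat w(\tau)&=\int_{\tau_0}^\tau S(\tau-\tau')(I-\Pi)\F(\tau')\,d\tau'-\int_\tau^\infty S(\tau-\tau')\Pi\F(\tau')\,d\tau',\\
\widehat\psi(t)&=\int_0^te^{(t-t')\A}\G(t')\,dt' .
\end{align*}
Since $\|\F(\tau')\|_\infty\leqslant Ce^{-3\tau'/16}$, Lemma~\ref{dich} gives
$$\|\widehat w(\tau)\|_{C_0^3}\leqslant Ce^{-\tau_0/16}e^{-\tau/8}=CT^{1/16}\lambda^{1/2}.$$
For $\vartheta\in(0,1)$, we have
$$\int_0^t(t-t')^{-\vartheta}(T-t')^{-5/4}\,dt'\leqslant C(T-t)^{-1/4-\vartheta}.$$
So \eqref{smooth} gives
\begin{equation}\label{psi}
\|\widehat\psi(t)\|_{\E_1}\leqslant C\lambda^{-17/8}\leqslant CT^{1/32}\lambda^{-9/4},\qquad\|\widehat\psi(t)\|_\infty\leqslant C\lambda^{-9/8}.
\end{equation}
By Lemma~\ref{est}, differences are estimated in the same way. For $T$ small, $(w,\psi)\mapsto(\widehat w,\widehat\psi)$ is thus a contraction of $\mathcal X_T$. Let $(w,\psi)$ be its fixed point.

\emph{Step 2: the solution.} We have $w(\tau)=S(\tau-\tau_0)w(\tau_0)+\int_{\tau_0}^\tau S(\tau-\tau')\F(\tau')\,d\tau'$, so \eqref{in} holds in the sense of distributions. Moreover, $w(\tau_0)$ is in the range of $\Pi$ and $\psi(0)=0$. Hence $v=\chi V+\psi$ belongs to $C([0,T);\E_1)$, and $v_0=\chi V(0)\in C_c^\infty(\Omega)$.

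The function $\chi V$ has a fixed compact support in $\Omega$ and satisfies
$$(\partial_t+\Delta^2-k\Delta)(\chi V)=-|\nabla v|^2-\G\in C([0,T);\E).$$
By $(\mathcal H_2)$, its mollifications in $x$ satisfy the variation of constants formula for $e^{t\A}$. Passing to the limit, so does $\chi V$. Adding the formula for $\psi$, we get
$$v(t)=e^{t\A}v_0-\int_0^te^{(t-t')\A}|\nabla v(t')|^2\,dt' .$$
By Lemma~\ref{LWP}, $v$ is the solution of \eqref{ACP} on $[0,T)$.

The remainder is $e=\lambda^{-2}\chi\,w(\tau,\xi/\lambda)+\psi$. By the definition of $\mathcal X_T$ and \eqref{psi}, $\|e\|_\infty\leqslant C\lambda^{-3/2}$ and $\|\nabla e\|_\infty\leqslant C\lambda^{-5/2}$. These are the stated bounds. They imply \eqref{rates}, and therefore $T_{\max}=T$.

\emph{Step 3: bounds away from $\Sigma$.} Suppose that $|v|+|\nabla v|=O((T-t)^{-\gamma})$ on every compact subset of $\Omega\setminus\Sigma$, for some $\gamma\in[1/16,5/8]$. By Step 2 and \eqref{decay}, this holds for $\gamma=5/8$. Let $\varphi$ be a test function supported in a small ball of $\Omega\setminus\Sigma$. On $\RR^n$, we have
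$$(\partial_t+\Delta^2)(\varphi v)=\sum_{|\beta|\leqslant2}\partial^\beta\big(c_\beta v+c_\beta'\cdot\nabla v\big)-\varphi|\nabla v|^2,$$
with smooth coefficients supported in the support of $\varphi$. By \eqref{kernel},
$$\|\varphi v(t)\|_{C^1_b}\leqslant C+C\int_0^t\Big((t-t')^{-3/4}(T-t')^{-\gamma}+(t-t')^{-1/4}(T-t')^{-2\gamma}\Big)dt' .$$
Since $\max(T-t,t-t')\leqslant T-t'\leqslant1$, the integrand is at most $2(t-t')^{-15/16}(T-t)^{-\gamma+1/16}$. So $\gamma$ may be replaced with $\gamma-1/16$. Ten such steps lead to $\gamma=0$. \qed

\section{Applications}\label{S5}

\subsection{Periodic problem and Cauchy problem}

\begin{Cor}
Let $n\geqslant16$ and $k\in\RR$. Let $\Omega$ be $\RR^n$ or a torus $\TT^n=\prod_{j=1}^n\RR/l_j\mathbb Z$ with arbitrary periods $l_j>0$. Then there is a real $v_0\in C_c^\infty(\Omega)$ such that the solution of \eqref{KS} is smooth on $[0,T)\times\Omega$ for some $T<+\infty$ and satisfies \eqref{rates}. Consequently, \eqref{KSvec} has a smooth solution with $\|\mathbf u(t)\|_\infty\to+\infty$ as $t\to T$.
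\end{Cor}

\begin{proof}
With $D(\A)=W^{4,p}(\Omega)$, assumptions $(\mathcal H_1)$, $(\mathcal H_2)$ and $(\mathcal H_3)$ are classical, and $(\mathcal H_4)$ holds on $\RR^n$. So Theorem~\ref{ThMain} applies on $\RR^n$, and on $\TT^n$ for $n\leqslant45$. Smoothness follows from parabolic regularity. On $\TT^n$ with $n\geqslant46$, we take a solution on the torus of the first $45$ variables and extend it as a constant in the other ones.
\end{proof}

\subsection{Cylinders}

\begin{Cor}
Let $n\geqslant16$, $k\in\RR$ and $\Omega=(x_-,x_+)\times\omega$, where $\omega$ is a bounded smooth domain of $\RR^{n-1}$. If $n\geqslant46$, assume that $\omega$ is invariant under the orthogonal transformations of the last $n-44$ variables. Then, for each of the five boundary conditions \eqref{BC}, the conclusions of Theorem~\ref{ThMain} hold for \eqref{KS}. In particular, for $16\leqslant n\leqslant45$, blow-up occurs at any prescribed point of $\Omega$.
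\end{Cor}

\begin{proof}
Let $A_0$ be the Dirichlet Laplacian in the UMD space $L^p(\omega)$. It is invertible, and $-A_0$ has bounded imaginary powers of arbitrarily small angle \cite{PS}. Let $D(\A)$ be the set of the functions
$$u\in W^{4,p}(x_-,x_+;L^p(\omega))\cap L^p(x_-,x_+;D(A_0^2)),\qquad\partial_1^2u\in L^p(x_-,x_+;D(A_0)),$$
which satisfy the chosen condition on the bases. By \cite{LMT}, Theorem 4.2, the operator $-\Delta^2$ with this domain generates an analytic $C_0$-semigroup on $L^p(\Omega)$.

Since $D(A_0^2)\subset W^{4,p}(\omega)$, the usual estimate of mixed derivatives gives $D(\A)\subset W^{4,p}(\Omega)$. The term $k\Delta$ then has relative bound zero. So $(\mathcal H_1)$, $(\mathcal H_2)$ and $(\mathcal H_3)$ hold for every $k$, and $(\mathcal H_4)$ follows from the symmetry of $\omega$.
\end{proof}

\begin{Rem}
Theorem~\ref{ThMain} remains true if a reaction term $g(v)=g_1v+g_2v^2$, with $g_1,g_2\in\RR$, is added to the equation. This covers a linear damping and a logistic growth. It suffices to add $g(\chi V+\psi)$ to $\G$. This term is $O(\lambda^{-9/2})$ in $\E$, so Lemma~\ref{est} is unchanged. In the last step of the proof, it is estimated like $|\nabla v|^2$.
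\end{Rem}

\end{document}
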